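# Non-Gaussian scaling limit and exponential mixing under weak pinning in the subcritical membrane model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the membrane model on $\mathbb Z^d$, $d=2,3$, as the strength $\varepsilon$ of a pinning potential tends to zero. On the scale $\varepsilon^{-1}$ for $d=2$ and $\varepsilon^{-2/5}$ for $d=3$, the infinite-volume field converges to a Euclidean invariant, non-Gaussian field: the continuum membrane tilted by its local time at zero. The limit does not depend on the shape of the potential, and it gives the exact asymptotics of the free energy, contact density and variance. For $\delta$-pinning in $d=2$ we show that all observables decorrelate exponentially, uniformly on this scale, and that the free energy is smooth for small $\varepsilon>0$. The proof combines a surface bound on the influence of boundary conditions with a coupling of pinned sets.

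## 1. The model and main results

The membrane model describes an interface that resists bending. We work in the subcritical dimensions $d\in\{2,3\}$, of which $d=2$ is the physical one. Let $|x|$ be the supremum norm, $B_k(x)=\{y\in\mathbb Z^d:|y-x|\le k\}$ and $B_k=B_k(0)$. Let $\Delta h(x)=\frac1{2d}\sum_{y\sim x}(h(y)-h(x))$.

**Definition 1.1.** For a finite set $\Lambda\subset\mathbb Z^d$, $\varepsilon\ge0$ and a probability measure $\mu$ on $\mathbb R$, the *pinned membrane model* is
$$P^{\varepsilon,\mu}_\Lambda(d\varphi)=\frac1{Z^{\varepsilon,\mu}_\Lambda}\,e^{-\frac12\sum_x(\Delta\varphi_x)^2}\prod_{x\in\Lambda}\big(d\varphi_x+\varepsilon\mu(d\varphi_x)\big)\prod_{x\notin\Lambda}\delta_0(d\varphi_x).$$

A uniform $\mu$ gives the square-well potential. For $\mu=\delta_0$ we speak of $\delta$-pinning, omit $\mu$, and call $A=\{x:\varphi_x=0\}$ the pinned set. We will see that the limits $P^\varepsilon=P^\varepsilon_{\mathbb Z^d}=\lim_\Lambda P^\varepsilon_\Lambda$ and $\mathcal F(\varepsilon)=\lim_N|B_N|^{-1}\log(Z^\varepsilon_{B_N}/Z^0_{B_N})$ exist.

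Our aim is to identify the field as $\varepsilon\to0$. Put
$$H=\frac{4-d}2,\qquad \xi=\varepsilon^{-1/(d-H)},\qquad \Phi^\varepsilon(x)=\xi^{-H}\varphi(\xi x),$$
where $\varphi$ is interpolated multilinearly.

Let $D_R$ be the Euclidean ball of radius $R$. The continuum membrane in $D_{2R}$ is the continuous centered Gaussian field $\Phi$ with Cameron–Martin space $H^2_0(D_{2R})$ and squared norm $(2d)^{-2}\int(\Delta h)^2$. Let $\mathcal L(O)=\lim_{\eta\to0}\int_O\delta_\eta(\Phi(x))\,dx$ be its local time at zero, where $\delta_\eta$ is the centered Gaussian density of variance $\eta$. We write $Q_R$ for the law of $\Phi$ reweighted by $e^{\mathcal L(D_R)}$ and normalized.

**Theorem 1.2 (Scaling limit).** *Let $d\in\{2,3\}$. The weak limit $Q=\lim_{R\to\infty}Q_R$ exists on $C(\mathbb R^d)$. Let $\Lambda_\varepsilon$ be finite or equal to $\mathbb Z^d$, with $\operatorname{dist}(0,\Lambda_\varepsilon^c)/\xi\to\infty$. Then under $P^\varepsilon_{\Lambda_\varepsilon}$, as $\varepsilon\to0$, the field $\Phi^\varepsilon$ converges to $Q$ in law and in all moments. The point process $\xi^{-1}A$ converges jointly with it.*

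*The law $Q$ is invariant under all isometries of $\mathbb R^d$ and mixing. It is not Gaussian: $\Phi(0)$ has a strictly positive fourth cumulant.*

**Theorem 1.3 (Critical behaviour and universality).** *There are $\rho_*,v_*\in(0,\infty)$, depending on $d$, such that as $\varepsilon\to0$*

| | $P^\varepsilon(0\in A)$ | $\mathcal F(\varepsilon)$ | $E^\varepsilon[\varphi_0^2]$ |
|---|---|---|---|
| $d=2$ | $\sim\rho_*\varepsilon^2$ | $\sim\frac12\rho_*\varepsilon^2$ | $\sim v_*\varepsilon^{-2}$ |
| $d=3$ | $\sim\rho_*\varepsilon^{6/5}$ | $\sim\frac56\rho_*\varepsilon^{6/5}$ | $\sim v_*\varepsilon^{-2/5}$ |

*Let $\mu=\mu_\varepsilon$ have uniformly bounded second moments, and let first $N\to\infty$, then $\varepsilon\to0$. Then $|B_N|^{-1}\log(Z^{\varepsilon,\mu}_{B_N}/Z^0_{B_N})\sim\mathcal F(\varepsilon)$. If $\varphi$ has law $P^{\varepsilon,\mu}_{B_N}$ and $x$ is an independent uniform site of $B_N$, then $\xi^{-H}\varphi(x+\xi\,\cdot)$ converges in law to the same $Q$.*

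**Theorem 1.4 (Exponential mixing).** *Let $d=2$. There are $\varepsilon_0,c,C>0$ such that for all $0<\varepsilon\le\varepsilon_0$, $k\ge1$ and $\Lambda\supset B_{100k}$, finite or equal to $\mathbb Z^2$,*
$$|E^\varepsilon_\Lambda f-E^\varepsilon f|+|\operatorname{cov}^\varepsilon_\Lambda(f,g)|\le Ce^{-c\varepsilon k}.\tag{1.1}$$
*Here $f$ is any function of the field in $B_k$, $g$ is any function of the field outside $B_{100k}$, and $|f|,|g|\le1$. Under $Q$, such functions of the field in $[-R,R]^2$ and outside $[-101R,101R]^2$ have covariance at most $Ce^{-cR}$.*

*Moreover, (1.1) holds with locally uniform constants on an open set $\mathcal U\supset(0,\varepsilon_0)$ of full Lebesgue measure in $(0,\infty)$, and $\mathcal F\in C^\infty(\mathcal U)$.*

Bolthausen, Cipriani and Kurt (2016) proved stretched-exponential decay of the height covariance for $d\ge4$. Exponential decay followed in Bolthausen, Cipriani and Kurt (2017) for $d\ge5$ and in Schweiger (2021) for $d\ge4$. For $d=2,3$, Sakagawa (2018) showed that $\mathcal F(\varepsilon)>0$. The unpinned scaling limit is due to Cipriani, Dan and Hazra (2019), building on Müller and Schweiger (2019). See Caravenna and Deuschel (2008) for $d=1$, and Bolthausen and Velenik (2001) for the critical behaviour of the pinned free field.

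Decay of the height covariance requires the pinned set to be dense enough. Our theorems require it to forget its boundary condition, although its points interact strongly on the scale $\xi$. The proof has two main steps. First, a comparison of free energies shows that a boundary at distance $r\xi$ has influence $O(1/r)$ on average over $\varepsilon$, and scaling removes the average. Second, for $d=2$ this leaves so few disagreements on each circle that a coupling can eliminate them all. We do not obtain an exponential rate of mixing for $d=3$, and we do not know whether $\mathcal U=(0,\infty)$.

Several ideas are borrowed. Monotonicity of the pinned set is due to Schweiger (2021). Lemma 2.4 follows a counting argument of Bolthausen and Velenik (2001). The use of Poincaré inequalities and cutoffs in Section 2.2 comes from Bolthausen, Cipriani and Kurt (2016), who credit Maz'ya. The comparison of free energies goes back to Lebowitz and Martin-Löf (1972). Quantitative forms appear for the random field Ising model in Ding and Xia (2021) and Aizenman, Harel and Peled (2020). We also draw on disagreement couplings (van den Berg and Maes, 1994), finite-size criteria (Martinelli and Olivieri, 1994) and local nondeterminism (Pitt, 1978).

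Section 2 collects general estimates. The three theorems are proved in Section 3.

## 2. General results on the membrane model

Constants $c,C$ depend only on $d$ and on an arbitrary fixed upper bound for $\varepsilon$. Radii and side lengths are rounded down to integers.

With forward differences $\nabla_i$, let $\mathcal E_U(h)=(2d)^{-2}\sum(\nabla_i\nabla_jh(x))^2$. The sum runs over all $(x,i,j)$ whose term involves only sites of $U$. For finitely supported $h$, summation by parts gives $\mathcal E(h):=\mathcal E_{\mathbb Z^d}(h)=\|\Delta h\|_2^2$.

**Lemma 2.1.** *Let $b\subset b'$ be cubes with sides between $4s$ and $1000s$. Let $T$ consist of one point from each of the $2^d$ corner cubes of side $s$ of $b$. Then*
$$\max_{b'}h^2\le Cs^{2H}\mathcal E_{b'}(h)+C\max_Th^2 .$$
*If $h=0$ on $T$, then also $\sum_{b'}|\nabla h|^2\le Cs^2\mathcal E_{b'}(h)$, and $|h(x)-h(y)|^2\le Cs^{2H-1}|x-y|\,\mathcal E_{b'}(h)$ on $b'$.*

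*Proof.* The discrete Poincaré inequality and the embedding $H^2\subset C^{1/2}$ give these bounds, without the term in $T$, for $h-a$ with a suitable affine $a$. The convex hull of $T$ contains a cube of side $2s$. Hence $\max_{b'}|a|+s|\nabla a|\le C\max_T|a|$, and the lemma follows. ∎

A *system* consists of a domain $U$, a quadratic form $q$ replacing $\mathcal E$, a set of *frozen* sites that always belong to $A$, and a set $W$ of other sites on which $\delta$-pinning acts. We use two kinds.

* The *clamped system* $(\Lambda,W)$ has $U=\mathbb Z^d$, $q=\mathcal E$, frozen set $\Lambda^c$ and $W\subset\Lambda$.
* The *free system* $P_L^-$, for $L\ge\xi$, has $U=W=B_L$ and $q=q_L^-:=\mathcal E_{B_L}+c_0L^{-2H}\sum_ah(a)^2$. Here $a$ runs over the corners of $B_L$, and $c_0$ is fixed in Lemma 2.2.

Freezing $B_L\setminus B_{L-2}$ turns $P^-_L$ into $P_L^+:=P^\varepsilon_{B_{L-2}}$. Conditioning on $A\setminus V$ amounts to freezing further sites and replacing $W$ by $W\cap V$. The *ball system* is the clamped system $(\xi D_{2R}\cap\mathbb Z^d,\ \xi D_R\cap\mathbb Z^d)$.

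Given $A$, the field has the Gaussian law $\mathbf N_A$ with form $q$, conditioned to vanish on $A$. We call its covariance $G_A$. Under $\mathbf N_A$,
$$\operatorname{var}\langle f,\varphi\rangle=\sup\{\langle f,h\rangle^2:\ q(h)\le1,\ h|_A=0\}.\tag{2.1}$$
Testing with a smooth bump gives
$$G_A(y,y)\ge c\operatorname{dist}(y,A)^{2H},\tag{2.2}$$
where the distance is capped at $L$ in the free system. In that system Lemma 2.1 also gives $G_\emptyset(y,y)\le CL^{2H}$.

Let $p(S|F)$ be the density at $0$ of $\varphi|_S$ under $\mathbf N_F$. It increases with $F$, and $p(S\cup S'|F)=p(S|F)\,p(S'|F\cup S)$. For $V\subset W$,
$$P(A\cap V=S\mid A\setminus V=F)=\frac{\varepsilon^{|S|}p(S|F)}{Z(V|F)},\qquad Z(V|F):=\sum_{S\subset V}\varepsilon^{|S|}p(S|F).$$
In particular, given all other sites, $y\in W$ is pinned with probability
$$\alpha_y(A)=\varepsilon\Big/\Big(\varepsilon+\sqrt{2\pi G_{A\setminus\{y\}}(y,y)}\Big).\tag{2.3}$$

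We say that $A$ is *$s$-dense in $V$* if it meets every cube of side $s$ contained in $V$. For $L\ge300$, let $\mathcal G(L,x)$ be the event that $A$ is $(L/100)$-dense in $B_{3L}(x)\setminus B_L(x)$. On this event, Lemma 2.1 gives
$$G_{A\setminus B_L(x)}(y,y)\le CL^{2H},\qquad y\in B_{3L}(x).\tag{2.4}$$

### 2.1. The random set of pinned points

**Lemma 2.2.** *The law of $A$ increases stochastically when sites are frozen or pinning strengths are increased. Suppose $B_L(x)\subset W$ and $B_{3L}(x)\subset U$. Given $A\setminus B_L(x)$, the law of $A\cap B_L(x)$ is dominated by the translate of $P_L^+$. On $\mathcal G(L,x)$ it dominates the translate of $P_L^-$.*

*Proof.* By Holley (1974), two laws are stochastically ordered if their one-site conditional probabilities are ordered at all ordered pairs of configurations. Since (2.3) increases with $A$ and $\varepsilon$, only the last claim needs an argument.

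Take $x=0$. For each corner $a$ of $B_L$, the cube $B_L(2a)$ meets $B_L$ only in $a$. On $\mathcal G(L,0)$, Lemma 2.1 gives $h(a)^2\le CL^{2H}\mathcal E_{B_L(2a)}(h)$ whenever $h$ vanishes on $A\setminus B_L$. With $c_0=1/C$ we get $q(h)\ge q_L^-(h)$. Now use (2.1) and (2.3). ∎

**Lemma 2.3.** *Allow site-dependent strengths $\varepsilon_y\le\varepsilon$. Let $w(y)$ be the minimum of $\xi$ and the distance from $y$ to the frozen set. Then $P(y\in A)\le C\varepsilon_yw(y)^{-H}$ at every unfrozen site. In particular $P(y\in A)\le C\xi^{-d}$ if $w(y)=\xi$.*

*Proof.* Let $M$ be the maximum of $P(z\in A)w(z)^H/\varepsilon$ over unfrozen $z$. Write $w=w(y)$ and let $0<a\le\frac12$. By (2.2),
$$P(y\in A)=\varepsilon_yE\big[(2\pi G_A(y,y))^{-1/2};\,y\notin A\big]\le C\varepsilon_y\Big((aw)^{-H}+\sum_{0<|z-y|\le aw}\frac{P(z\in A)}{|z-y|^H}\Big).$$
In the sum $w(z)\ge w/2$, and $\varepsilon w^{d-H}\le1$. So the right side is at most $C\varepsilon_yw^{-H}(a^{-H}+Ma^{d-H})$. A small fixed $a$ gives $M\le C$, and then the claim. ∎

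**Lemma 2.4.** *There is an integer $\ell\in[\xi,C\xi]$ with the following property. Tile $\mathbb Z^d$ by cubes of side $\ell$, called cells. Take a connected family of $n$ cells in $W\setminus F$ on which $G_F(y,y)\le CL^{2H}$, where $L\ge\xi$. Then*
$$\sum_S\varepsilon^{|S|}p(S|F)\ge c\,(\xi/L)^Ce^n,$$
*where $S$ runs over the subsets of their union that meet every cell.*

*Proof.* Take $\ell\in4\mathbb N$. Order the cells so that each one after the first shares a face with an earlier one. In each cell in turn, pin one point in every corner cube of side $\ell/4$. In the first cell the conditional variances are at most $CL^{2H}$. In later cells they are at most $C\ell^{2H}$, by Lemma 2.1 applied to the earlier neighbour. Summing over the positions gives the lower bound $c(\xi/L)^C(c\varepsilon\ell^{d-H})^{2^d(n-1)}$. Choose $\ell/\xi$ large. ∎

**Lemma 2.5.** *Let $L\ge\xi$, and let every site of $B_L(x)$ be frozen or in $W$. If $G_F(y,y)\le CL^{2H}$ on $B_L(x)$, then*
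$$P\big(A\text{ is not $s$-dense in }B_L(x)\mid A\setminus B_L(x)=F\big)\le C(L/\xi)^Ce^{-c(s/\xi)^d}.\tag{2.5}$$
*Moreover,*
$$P(\mathcal G(L,x)^c)\le Ce^{-c(L/\xi)^d}\tag{2.6}$$
*holds under $P^\varepsilon_\Lambda$ for all $\Lambda$ and $x$. For $x\in B_{M/2}$ and $L\le M/6$ it also holds under $P^-_M$, and in the ball system with $M=R\xi/2$.*

*Proof.* We may assume $s\ge8\ell$. Given everything outside it, a cube $b\subset W$ of side $s/2$ is empty with probability $1/Z(b|\cdot)$. Lemma 2.4 and a union bound over a grid of such cubes give (2.5).

By (2.4) and (2.5),
$$P\big(\mathcal G(3^jL,x)^c\cap\mathcal G(3^{j+1}L,x)\big)\le Ce^{-c(3^jL/\xi)^d}.$$
Under $P^\varepsilon_\Lambda$ the event $\mathcal G(3^jL,x)$ is certain for large $j$, so we can sum over $j$. In the other two cases we stop at the last $j$ with $3^jL\le M/6$. At that scale (2.5) applies directly, because all variances are at most $CM^{2H}$. ∎

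By (2.4) and (2.6), all moments of $\xi^{-H}\varphi_x$ under $P^\varepsilon_\Lambda$ are bounded uniformly in $\varepsilon$, $\Lambda$ and $x$. The characteristic function $E^\varepsilon_\Lambda e^{i\langle f,\varphi\rangle}=E^\varepsilon_\Lambda e^{-\langle f,G_Af\rangle/2}$ decreases with $\Lambda$, by Lemma 2.2. Hence the weak limit $P^\varepsilon$ exists and is translation invariant. Zero sets converge too, since $P^\varepsilon_\Lambda(0<|\varphi_x|<\eta)\le C\eta$ by (2.2). It therefore suffices to prove our estimates for finite $\Lambda$.

Finally, $P^\varepsilon_\Lambda(0\in A)$ decreases to $\rho(\varepsilon):=P^\varepsilon(0\in A)$, and it is at most $C\varepsilon$ when $0\in\Lambda$. Differentiating $\log Z^\varepsilon_{B_N}$ thus gives
$$\mathcal F(\varepsilon)=\int_0^\varepsilon\rho(t)\,\frac{dt}t .\tag{2.7}$$

### 2.2. Screening by a deterministic pinned set

For disjoint $B$ and $S$, let $I_F(B;S)$ be the mutual information of $\varphi|_B$ and $\varphi|_S$ under $\mathbf N_F$. If $\mathsf P_B$ is the orthogonal projection onto the span of $\varphi|_B$, then
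$$I_F(B;S)=\log\frac{p(B\setminus F\,|\,F\cup S)}{p(B\setminus F\,|\,F)}=-\tfrac12\log\det(1-\mathsf P_S\mathsf P_B\mathsf P_S).$$
This is symmetric in $B$ and $S$, and it obeys the chain rule
$$I_F(B;S)=I_F(B';S)+I_{F\cup B'}(B;S),\qquad B'\subset B.$$
The density of $\varphi|_B$ under $\mathbf N_{F\cup S}$ relative to $\mathbf N_F$ is largest at $0$, so it is at most $e^{I_F(B;S)}$.

Let $\operatorname{cor}_F(k,k')$ be the largest correlation between linear functionals of the field in $B_k$ and outside $B_{k'}$. Suppose $k\le l-2$, $S\cap B_l=\emptyset$, and $Y$ is in the span of $\varphi|_S$. By the Markov property, $\mathsf P_{B_l}Y$ depends only on $B_l\setminus B_{l-2}$. Therefore
$$\|\mathsf P_{B_k}Y\|\le\operatorname{cor}_F(k,l-2)\,\|\mathsf P_{B_l}Y\|.\tag{2.8}$$
Comparing eigenvalues and using the convexity of $-\log(1-t)$, we obtain
$$I_F(B_k;S)\le\operatorname{cor}_F(k,l-2)^2\,I_F(B_l;S).\tag{2.9}$$

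**Lemma 2.6.** *Let $A$ be $s$-dense in $B_l\setminus B_k$, where $B_l\subset U$ and $l-k\ge4s$. For $10\le t\le l-k$,*
$$1-\operatorname{cor}_A(k,k+t)^2\ge c(1+s/t)^{-4},\qquad\operatorname{cor}_A(k,k+t)\le Ce^{-ct/s}.$$

*Proof.* Take a cutoff $0\le\chi\le1$ that equals $1$ on $B_{k+2}$, vanishes outside $B_{k+t-2}$, and has $j$-th derivatives $O(t^{-j})$. Cover the annulus, with bounded overlap, by cubes of side $4s$ inside it. For $h$ vanishing on $A$, Leibniz' rule and Lemma 2.1 give $q(\chi h)\le C(1+s/t)^4q(h)$.

If $f$ is supported in $B_k$ and $g$ outside $B_{k+t}$, then $\langle f,h\rangle=\langle f+g,\chi h\rangle$. By (2.1),
$$\operatorname{var}\langle f,\varphi\rangle\le C(1+s/t)^4\operatorname{var}\langle f+g,\varphi\rangle .$$
Minimizing over $g$ gives the first bound. For the second, apply the first in successive annuli of width $10s$ and multiply, using (2.8). ∎

**Lemma 2.7.** *In the same setting, let $t=l-k\ge100s$ and $S\cap B_l=\emptyset$. Then*
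$$I_{A\setminus B_k}(B_k;S)\le\frac{Ce^{-ct/s}}{t^4}\sum_{y\in B_l\setminus B_k}(G_A-G_{A\cup S})(y,y)\le C(l/s)^{d-1}e^{-ct/s}.$$

*Proof.* The second inequality holds because $G_A(y,y)\le Cs^{2H}$ in the annulus. For the first, put $F=A\setminus B_k$ and $m=k+t/2$. By (2.9) and the chain rule,
$$I_F(B_k;S)\le\operatorname{cor}_F(k,m-2)^2\,\big(I_F(B_k;S)+I_A(B_m;S)\big).$$
Lemma 2.6 then gives $I_F(B_k;S)\le Ce^{-ct/s}I_A(B_m;S)$. It also gives $\operatorname{cor}_A(m,l)\le1-c$, so that
$$I_A(B_m;S)\le C\sum_i\|\mathsf P_{B_m}Y_i\|^2 .$$
Here $(Y_i)$ is an orthonormal basis of the span of $\varphi|_S$ under $\mathbf N_A$. The functions $h_i=\operatorname{cov}(Y_i,\varphi_\cdot)$ satisfy $\sum_ih_i(y)^2=(G_A-G_{A\cup S})(y,y)$.

Take a smooth cutoff $\chi$ as above, equal to $1$ on $B_{m+5}$ and to $0$ outside $B_{l-5}$. By (2.1), $\|\mathsf P_{B_m}Y_i\|^2\le q(\chi h_i)$. It remains to prove, for $h=h_i$, the Caccioppoli inequality
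$$\|\Delta(\chi h)\|^2\le Ca^2,\qquad a:=t^{-2}\|h\|_{\ell^2(B_l\setminus B_k)}.\tag{2.10}$$

For unit vectors $e$, set $\omega_e=\chi(\cdot+e)-\chi$ and $T_jh=\frac1{2d}\sum_e\omega_e^j\,h(\cdot+e)$. Then
$$\Delta(\chi h)=\chi\Delta h+T_1h,\qquad\Delta(\chi^2h)=\chi^2\Delta h+2\chi T_1h+T_2h.$$
Since $\chi^2h$ vanishes on $A\cup S$, we have $\langle\Delta h,\Delta(\chi^2h)\rangle=0$. Hence
$$\|\Delta(\chi h)\|^2=\|T_1h\|^2-\langle\Delta h,T_2h\rangle .\tag{2.11}$$
Pairing $e$ with $-e$ and then summing by parts gives
$$\|T_1h\|^2\le C\sum_e\|\nabla(\omega_eh)\|^2+Ca^2\le C\sum_e|\langle\omega_e^2h,\Delta h\rangle|+Ca^2 .$$
As $\chi$ is smooth and nonnegative, $\omega_e^2\le C(t^{-2}\chi+t^{-4})$. With $b=\|\chi\Delta h\|$, both terms on the right of (2.11) are therefore at most $C(ab+a^2)$ in absolute value. Since $b\le\|\Delta(\chi h)\|+\|T_1h\|$, we get $b\le Ca$, and (2.10) follows. ∎

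### 2.3. From screening to couplings

Let $B\subset W$, and let $F\subset F'$ be two pinned configurations outside $B$. We measure their distance by
$$I=I_F(B;F'),\qquad X=1-e^{-I}.$$

**Lemma 2.8.** *The conditional laws of $\varphi|_B$ satisfy $P(\cdot|F')\le e^IP(\cdot|F)$. For each $B'\subset B$, the two laws of the pinned set in $B'$ have a coupling $S\subset S'$ with $P(S'\ne S\mid S)\le X$.*

*Proof.* The Gaussian densities have ratio at most $e^I$, and $Z(B|F')\ge Z(B|F)$. This proves the first claim. Next, $1\le p(S|F')/p(S|F)\le e^I$ for $S\subset B$. So the two laws $\zeta,\zeta'$ in $B'$ satisfy $\zeta'\ge e^{-I}\zeta$. Put the mass $\zeta\wedge\zeta'$ on the diagonal. The remainders are still stochastically ordered, so they can be coupled monotonically. ∎

Given a system $P$ and $V\subset W$, let $P'$ be obtained by freezing all sites outside $V$. We call $(P,P')$ the *pair attached to $V$*, and write
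$$u(y)=P'(y\in A)-P(y\in A)\ge0 .$$

**Lemma 2.9.** *Let $k\ge\xi$, $B=B_k(x)$ and $B_{3k}(x)\subset V$. Take any coupling $A\subset A'$ of the pair, and define $X$ from $A\setminus B$ and $A'\setminus B$. Then*
$$E[X;\,A\in\mathcal G(k,x)]\le C\sum_{y\in B_{3k}(x)}u(y).$$
*The laws of $\varphi|_B$ under $P$ and $P'$ thus have total variation distance at most $P(\mathcal G(k,x)^c)+C\sum_{B_{3k}(x)}u$.*

*Proof.* The sets differ in $B_{3k}(x)$ with probability at most $\sum u(y)$. Suppose they agree there and $\mathcal G(k,x)$ holds. Then Lemma 2.7, (2.3) and (2.4) give
$$X\le Ck^{-4}\sum_{y\in B_{3k}(x)}(G_A-G_{A'})(y,y)\le\frac{Ck^{3H-4}}\varepsilon\sum_{y\in B_{3k}(x)}\big(\alpha_y(A')-\alpha_y(A)\big).$$
Here $k^{3H-4}/\varepsilon=(\xi/k)^{d-H}\le1$. Each summand on the right is nonnegative and has mean $u(y)$. The last claim follows from Lemma 2.8. ∎

For $m\ge3k\ge3\xi$, let $\tau(k,m)$ be the supremum over finite $\Lambda\supset B_m$ of $P^\varepsilon_\Lambda(\mathcal G(k,0)^c)+\sum_{B_{3k}}u$, where $u$ belongs to the pair $(P^\varepsilon_\Lambda,P^\varepsilon_{B_m})$.

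**Lemma 2.10.** *Let $n\ge3m$ and $\Lambda\supset B_n$. Let $f$ and $g$ depend on the field in $B_k$ and outside $B_n$ respectively, with $|f|,|g|\le1$. Then*
$$|E^\varepsilon_\Lambda f-E^\varepsilon f|\le C\tau(k,m),\qquad|\operatorname{cov}^\varepsilon_\Lambda(f,g)|\le C\tau(k,m)+C\tau(m,n)^{1/2}.$$

*Proof.* Let $F=A\setminus B_m$. Lemma 2.9, applied conditionally on $F$, gives
$$E\big|E[f|F]-E^\varepsilon_{B_m}f\big|\le C\tau(k,m).$$
This proves the first claim and bounds $\operatorname{cov}(E[f|F],E[g|F])$.

Put $J=I_F(B_m;B_n^c)$ and let $S\subset B_m$. By the chain rule, both $I_{F\cup S}(B_m;B_n^c)$ and $I_F(S;B_n^c)$ are at most $J$. By Pinsker's inequality, $f$ and $g$ have covariance $O(\sqrt J)$ under $\mathbf N_{F\cup S}$. The density bound gives $|\mathbf N_{F\cup S}(g)-\mathbf N_F(g)|\le2J$. Hence $|\operatorname{cov}(f,g|F)|\le C(1-e^{-J})^{1/2}$. Lemma 2.9, for the pair attached to $B_n$, gives $E[1-e^{-J}]\le C\tau(m,n)$. ∎

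## 3. Proof of the main results

### 3.1. The continuum limit in finite volume

We consider either the free system on $B_L$, with $D=O=[-1,1]^d$, or the clamped system $(LD\cap\mathbb Z^d,\ LO\cap\mathbb Z^d)$, with $O\Subset D$ concentric open cubes or balls. The corresponding continuum Gaussian field has form $(2d)^{-2}\int_D|\nabla^2h|^2$. It is taken on $H_0^2(D)$ in the clamped case, and on $H^2(D)$ with $c_0\sum_ah(a)^2$ added in the free case. Let $p(x_1,\dots,x_n)$ be the density at $0$ of its values at $x_1,\dots,x_n$.

**Lemma 3.1.** *Let $L\to\infty$ and $\varepsilon L^{d-H}\to\lambda\in(0,\infty)$. Then $L^{-H}\varphi(L\,\cdot)$ and $L^{-1}A\cap O$ converge jointly in law. In the limit, $n$ points in $O$ have weight proportional to $\lambda^np(x_1,\dots,x_n)\,dx/n!$, and the Gaussian field is conditioned to vanish at them. The expected number of points in any cube converges. The limiting field is the Gaussian field reweighted by $e^{\lambda\mathcal L(O)}$.*

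*Proof.* Let $x_L\to x$. The rescaled unpinned covariance $L^{-2H}G(Lx_L,L\,\cdot)$ minimizes $\frac12q(L^Hh(\cdot/L))-h(x_L)$. By Lemma 2.1 these minimizers have bounded energy and are precompact in the uniform norm. Along a convergent subsequence, their second difference quotients converge weakly in $L^2$ to the Hessian of the limit. So the limit lies in the continuum energy space, and the energy is lower semicontinuous. Testing against smooth functions, which are dense, identifies the limit as the continuum minimizer.

Thus the covariances converge uniformly. By (2.2), so do the covariances conditioned at finitely many points with distinct limits. The Hölder bound of Lemma 2.1 gives tightness of the conditioned Gaussian fields.

By (2.2), the rescaled densities $p_L=L^{Hn}p$ satisfy
$$p_L(x_1,\dots,x_n)\le\prod_iC'\big(1\wedge\operatorname{dist}(x_i,\{x_1,\dots,x_{i-1}\})\big)^{-H},$$
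where $C'$ may depend on $D$ and $O$. For $0<a<d$, the Riemann sum over $x_i$ of $(1\wedge\operatorname{dist})^{-a}$ is at most $C'i^{a/d}$, as one sees by splitting at distance $i^{-1/d}$. Taking $a=3H/2$ gives uniform integrability for fixed $n$. Taking $a=H$ bounds the total weight of $n$ points by $(C'\lambda)^n(n!)^{H/d-1}$, which decays faster than exponentially. This proves the convergence statements.

For bounded continuous $f$, the quantity $E[f(\Phi)\prod_i\delta_{\eta_i}(\Phi(x_i))]$ is bounded by $\|f\|_\infty p(x)$. As the $\eta_i$ tend to $0$, it converges to $p(x)E[f\mid\Phi(x_i)=0\ \forall i]$. Therefore $\int_O\delta_\eta(\Phi)$ is Cauchy in $L^2$ and has bounded exponential moments of all orders. Expanding the exponential gives the last claim. ∎

### 3.2. The influence of the boundary

Define
$$\theta(L)=P_L^+(0\in A)-P_L^-(0\in A),\qquad\Theta(L)=L^d\theta(L).$$
By Lemmas 2.2 and 2.3, the pair attached to any $V\supset B_{3L}(y)$ satisfies
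$$u(y)\le\theta(L)+C\xi^{-d}P(\mathcal G(L,y)^c).\tag{3.1}$$
The same holds when both measures are conditioned on pins outside $B_L(y)$.

**Proposition 3.2.**

*(a) There is $K\ge1$ such that for every large $\beta$ there is $\gamma\in[\beta,2\beta]$ with $\Theta(10\lfloor\gamma\xi\rfloor)\le K\beta^{d-1}$ for all sufficiently small $\varepsilon$.*

*(b) For almost every $\varepsilon>0$, $\liminf_{L\to\infty}L^{1-d}\Theta(L)<\infty$.*

*Proof.* Let $\mathcal N=|A\cap B_{L/2}|$. Apply Lemma 2.2 and (2.6) to the boxes $B_L(-y)$ inside $B_{10L}$, and sum over $y\in B_{L/2}$. This gives
$$\Theta(10L)\le C\,(E_L^+\mathcal N-E_L^-\mathcal N)+C.\tag{3.2}$$

*Step 1: an averaged bound.* Fix $\varepsilon_1$, and put $t=200\,\ell(\varepsilon_1)$ and $r=L/\xi(\varepsilon_1)$, where $L\ge10t$. Let
$$N(L,\varepsilon)=E^\varepsilon_{B_{L-t}}\mathcal N-E_L^-\mathcal N\ \ge\ E_L^+\mathcal N-E_L^-\mathcal N\ \ge0 .$$
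We claim that
$$\int_{\varepsilon_1}^{2\varepsilon_1}N(L,\varepsilon)\,\frac{d\varepsilon}\varepsilon\le Cr^{d-1}.\tag{3.3}$$

We work in the free system. Split $B_L$, from the outside in, into three shells $R_0,R_1,R_2$ of width $t$ and the core $R_3=B_{L-3t}$. Set
$$\Psi(\varepsilon)=\log\frac{Z(R_1\cup R_2\cup R_3\,|\,R_0)}{Z(R_1|R_0)\,Z(B_L|\emptyset)} .$$
We divide by $Z(R_1|R_0)$ because, for $d=2$, Lemma 2.3 loses a factor $\log\xi$ next to a frozen boundary.

By Lemma 2.3, raising the strength from $0$ to $\varepsilon$ on a shell changes $\log Z$ by at most $Cr^{d-1}$, provided the shell is at distance at least $\xi$ from the frozen set. In particular $Z(B_L|\emptyset)\le e^{Cr^{d-1}}Z(R_3|\emptyset)$. The numerator of $e^\Psi$ is at least $Z(R_1|R_0)Z(R_3|\emptyset)$, so $\Psi\ge-Cr^{d-1}$.

Switching off the pinning on $R_2$ shows that the numerator is at most
$$e^{Cr^{d-1}}Z(R_1|R_0)\,Z(R_3|R_0\cup R_1).$$
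If $F\subset R_2$ meets every cell contained in $R_2$, then it is $2\ell$-dense there. By Lemma 2.7,
$$Z(R_3|R_0\cup R_1)\le Z(R_3|R_0\cup R_1\cup F)\le e^{Cr^{d-1}}Z(R_3|F).$$
Multiply by $\varepsilon^{|F|}p(F|\emptyset)$ and sum over such $F$. Lemma 2.4 yields $Z(R_3|R_0\cup R_1)\le e^{Cr^{d-1}}Z(B_L|\emptyset)$. Hence $|\Psi|\le Cr^{d-1}$.

The derivative of each $\log Z$ in $\log\varepsilon$ is an expected number of pins. By Lemma 2.2, the numerator has more pins in $R_1$ than $Z(R_1|R_0)$. It also pins each site of $R_2\cup R_3$ with higher probability than the free system. The free system has on average at most $Cr^{d-1}$ pins in $R_0\cup R_1$. Thus $\varepsilon\Psi'(\varepsilon)\ge N(L,\varepsilon)-Cr^{d-1}$, which proves (3.3). Part (b) follows from (3.2), (3.3) and Fatou's lemma.

*Step 2: scaling.* Fix $\beta$ and take $\varepsilon_1=(\beta/L)^{d-H}$. By (3.3) and Fatou's lemma, there is $\gamma\in[\beta,2\beta]$ such that
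$$\liminf_{L\to\infty}N\big(L,(\gamma/L)^{d-H}\big)\le C\beta^{d-1}.\tag{3.4}$$
We transfer this bound to arbitrary $\varepsilon\to0$ with $L=\lfloor\gamma\xi\rfloor$. Both families have $\varepsilon L^{d-H}\to\gamma^{d-H}$. By Lemma 3.1, $E_L^-\mathcal N$ has the same limit $n^-$ along both.

Let $D$ be the centered open cube of half-side $1-1/(2\beta)$, and let $O=(1-\eta)D$. In the corresponding clamped system, $E\mathcal N$ also has a common limit $n_\eta$. This system is dominated by $P^\varepsilon_{B_{L-t}}$, so (3.4) gives $n_\eta-n^-\le C\beta^{d-1}$.

Under $P_L^+$, the shell $L(D\setminus O)$ contains a pin with probability at most $C_\beta\eta+o(1)$, by Lemma 2.3. Condition on the pins outside $LO$. If the shell is empty, the conditional law is dominated by the clamped system just defined. In any case the conditional mean of $\mathcal N$ is at most $C_\beta$. Hence $\limsup E_L^+\mathcal N\le n_\eta+C_\beta\eta$. Let $\eta\to0$ and use (3.2). ∎

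### 3.3. From finite to infinite volume

*Proof of Theorem 1.2.* Let $R$ be large and $M=R\xi/2$. Let $P$ be the ball system or any $P^\varepsilon_\Lambda$ with $\Lambda\supset B_M$. The pair attached to $B_M$ has $P'=P^\varepsilon_{B_M}$ in both cases. Proposition 3.2(a) with $\beta=R/300$, together with (3.1) and (2.6), gives
$$u(y)\le\frac C{R\,\xi^d},\qquad y\in B_{M/2},\quad\varepsilon<\varepsilon(R).\tag{3.5}$$
Let $1\le a\le R/12$. By Lemma 2.9, the laws of the field on $B_{a\xi}$ under any two such systems have total variation distance at most
$$C(e^{-ca^d}+a^d/R).\tag{3.6}$$
The same expression bounds $\tau(a\xi,M)$.

By Lemma 3.1 with $L=\xi$, the rescaled ball system converges to $Q_R$, jointly with its pins in $D_R$. Choose a complete metric for local convergence of fields and point measures, such that agreement on a large window implies small distance. By (3.6), the Prokhorov distance between the rescaled $P^\varepsilon_{\Lambda_\varepsilon}$ and the rescaled ball system vanishes as $\varepsilon\to0$ and then $R\to\infty$. So the limits of the ball systems form a Cauchy family, and its limit is also that of $P^\varepsilon_{\Lambda_\varepsilon}$. Moments converge because they are all uniformly bounded.

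The law $Q$ inherits invariance under orthogonal maps from $Q_R$, and under translations from $P^\varepsilon$. It is mixing by Lemma 2.10 and (3.6), applied with $\xi\ll k\ll m\ll n$.

Given $A$, the variable $\Phi^\varepsilon(0)$ is centered Gaussian with variance $v=\xi^{-2H}G_A(0,0)$. Its fourth cumulant is therefore $3\operatorname{var}(v)$. By Lemma 2.3 and (2.2), $P(v\ge v_0)\ge\frac12$ for some $v_0>0$ and all small $\varepsilon$.

Now take a cube of side $4s$ containing $0$, with $s=a'\xi$ and $a'$ small. By Lemma 2.1, $v\le v_0/2$ if $A$ meets all its corner cubes of side $s$. The event $\mathcal G(C\xi,0)$ has probability at least $\frac12$. On it, each corner cube $b$ has $Z(b|\cdot)\ge1+c\varepsilon s^d\xi^{-H}\ge1+c'$, whatever the other pins. So $P(v\le v_0/2)$ is bounded away from zero, and so is $\operatorname{var}(v)$. ∎

*Proof of Theorem 1.3 for $\delta$-pinning.* The variance asymptotics follow with $v_*=Q[\Phi(0)^2]\ge v_0/2$. By (3.5), $|B_\xi|\rho(\varepsilon)$ is within $C/R$ of the expected number of pins in $B_\xi$ in the ball system. That number converges by Lemma 3.1. Hence $\xi^d\rho(\varepsilon)$ has a finite limit $\rho_*$, which is positive by (2.6). Now (2.7) gives $\mathcal F(\varepsilon)\sim(1-H/d)\rho_*\xi^{-d}$. ∎

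### 3.4. Exponential mixing in the plane

Given a pair $(P,P')$ and nested boxes centered at $x$ inside $V$, we use the following *shell coupling*. Sample $A\subset A'$ outside the largest box. Then reveal the shells between consecutive boxes from the outside in, each time with the coupling of Lemma 2.8. Finish with any monotone coupling in the smallest box.

At each stage, the unrevealed part of either set has its own conditional law given its revealed part. For the box with index $i$, let $I_i$ and $X_i$ be the distances of Section 2.3. Let $Y_i$ be the difference of the two conditional probabilities that $x$ is pinned. In the order of revealing, the $Y_i$ form a martingale with mean $u(x)$. By Lemmas 2.8 and 2.3, for boxes of radius at least $\xi$,
$$0\le Y_i\le C\xi^{-d}X_i .\tag{3.7}$$

The next lemma is the only place where we need $d=2$.

**Lemma 3.3.** *Let $d=2$ and $K\ge1$. If $r=L/\xi\ge r_0(K)$ and $\Theta(L)\le Kr$, then*
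$$\Theta(100L)\le\tfrac12\Theta(L)+1/r .$$

*Proof.* Consider the pair $(P^-_{100L},P^+_{100L})$. By (3.1) and (2.6),
$$u\le CK/(L\xi)\quad\text{on }B_{30L}.$$
Put $n=\lfloor\sqrt r\rfloor$ and $m=\lfloor10L/n\rfloor$. Run the shell coupling with radii $k_i=20L-im$ for $0\le i\le n$. Let $\mathcal D$ be the event that $A$ is $s$-dense in $B_{30L}$, where $s=C_1\xi\sqrt{\log r}$. For $C_1$ large, (2.5) gives $P(\mathcal D)\to1$ as $r\to\infty$.

We first bound $I_i$ on $\mathcal D$, adding the pins of $A'$ by the chain rule. Those outside $B_{30L}$ contribute at most $C$ in total, by Lemma 2.7. We add the others one at a time. By Lemma 2.6, a pin at distance $t>10$ from $B_{k_i}$ contributes at most $C\psi(t/s)$, where
$$\psi(a)=e^{-ca}\log(2+1/a).$$
This also holds for $t\le10$, since the conditional variances of such a site lie between $c$ and $Cs^2$. There are at most $CL$ sites at each distance, and $\psi$ is decreasing and integrable. Therefore
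$$E[I_i;\mathcal D]\le C+\frac{CK}\xi\sum_{t\ge1}\psi(t/s)\le CK\sqrt{\log r}.$$

By Markov's inequality, with probability tending to one, at least $n/2$ of the indices $i<n$ have $I_i\le\frac14\log r$. At each such index, the two sets agree on the whole next shell with conditional probability at least $e^{-I_i}\ge r^{-1/4}$. The probability that $n/2$ such attempts all fail is at most $(1-r^{-1/4})^{n/2}$, which tends to zero.

If the sets agree on $B_{k_i}\setminus B_{k_{i+1}}$ and $\mathcal D$ holds, then Lemma 2.7 gives
$$I_{i+1}\le C(L/s)e^{-cm/s}\le r^{-4}.$$
Stop at the first $i$ with $I_i\le r^{-4}$, or at $n$ if there is none. We have shown that the second case has probability at most $\delta_K(r)$, where $\delta_K(r)\to0$. Use (3.7) in the first case and the conditional form of (3.1) in the second. Optional stopping gives
$$\theta(100L)\le C\xi^{-2}r^{-4}+\delta_K(r)\,\theta(L)+C\xi^{-2}e^{-cr^2}.$$
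Multiply by $(100L)^2$ and take $r$ large. ∎

**Lemma 3.4 (Finite-size criterion).** *There are $c_1,r_1>0$ such that the following holds if $r=L/\xi\ge r_1$ and $\Theta(L)\le c_1$. For all $V\subset\Lambda$, the pair $(P^\varepsilon_\Lambda,P^\varepsilon_V)$ satisfies*
$$u(x)\le C\xi^{-d}e^{-n(x)/L}\qquad\text{whenever }n(x):=\operatorname{dist}(x,V^c)\ge9L .$$

*Proof.* Suppose $n(x)\ge18L$. Let $L_j=3^jL$, and let $J\ge1$ be maximal with $3L_J\le n(x)/2$. Run the shell coupling with the boxes $B_{L_j}(x)$ for $j=J,\dots,0$. Write $E_j$ for expectation given what has been revealed outside $B_{L_j}(x)$.

For $j\ge1$ let $\mathcal G_j=\{A\in\mathcal G(L_j,x)\}$. Let $\mathcal G_0$ be the event that $A$ is $\xi\sqrt r$-dense in $B_{3L}(x)\setminus B_L(x)$. It implies $\mathcal G(L,x)$. By (2.4) and (2.5),
$$E_j\mathbf 1_{\mathcal G_{j-1}^c}\le\kappa_j:=Ce^{-c3^j\sqrt r}\qquad\text{on }\mathcal G_j .$$
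The events $\mathcal G_0\cap\mathcal G_1$, $\mathcal G^c_{j-1}\cap\mathcal G_j$ for $1\le j\le J$, and $\mathcal G_J^c$ cover all cases. Hence
$$u(x)\le E[Y_0;\mathcal G_0\cap\mathcal G_1]+\sum_{j=1}^JE[Y_{j-1};\mathcal G_{j-1}^c\cap\mathcal G_j]+C\xi^{-d}P(\mathcal G_J^c).$$

If the sets agree on $B_{L_j}(x)\setminus B_{L_{j-1}}(x)$, then $X_{j-1}\le X_j$ by the chain rule. They disagree there with probability at most $X_j$, even given $A$ on that shell. By (3.7),
$$E_j[Y_{j-1};\mathcal G^c_{j-1}]\le C\xi^{-d}\kappa_jX_j\qquad\text{on }\mathcal G_j.$$

On $\mathcal G_0$ we have $Y_0\le\theta(L)$, by Lemma 2.2. We use this bound if $I_1>1$, or if the sets disagree on the last shell. In the remaining case, (2.9), the chain rule and Lemma 2.6 give $I_0\le Ce^{-c\sqrt r}I_1\le Ce^{-c\sqrt r}X_1$. After adjusting the constants in $\kappa_j$, we obtain
$$E_1[Y_0;\mathcal G_0]\le C\big(\theta(L)+\xi^{-d}\kappa_1\big)X_1 .$$
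Lemma 2.9 and (2.6) now yield the linear inequality
$$u(x)\le C\theta(L)\sum_{B_{9L}(x)}u+C\xi^{-d}\sum_{j=1}^J\kappa_j\sum_{B_{3L_j}(x)}u+C\xi^{-d}e^{-c(n(x)/\xi)^d}.$$

Let $M$ be the maximum of $\xi^du(x)e^{n(x)/L}$ over the finitely many $x$ with $n(x)\ge9L$. Sites with $n(x)<18L$ contribute at most $C$, by Lemma 2.3. Every site $y$ in the sums above has $n(y)\ge9L$. Thus
$$M\le C+CM\Big(\Theta(L)+\sum_{j\ge1}\kappa_j(3^jr)^de^{3^{j+1}}\Big).$$
The coefficient of $M$ is at most $\frac12$ when $c_1$ is small and $r_1$ is large. ∎

*Proof of Theorem 1.4.* The hypothesis of Lemma 3.3 passes from $L$ to $100L$. If it holds at one scale $L=r\xi$, then
$$\Theta(100^jL)\le2^{-j}(Kr+3)\qquad\text{for all }j.$$
Take $K$ from Proposition 3.2(a), and fix a large $\beta\ge\max(r_0(K),r_1)$. For all small $\varepsilon$, Lemma 3.4 then applies at a scale of at most $C\xi$. It follows that $\tau(k,10k)\le Ce^{-ck/\xi}$ for $k\ge C\xi$, and Lemma 2.10 gives (1.1). For smaller $k$ the bound is trivial. It passes to $P^\varepsilon$ and $Q$ for continuous local functions, and then to all bounded functions by approximation.

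By Proposition 3.2(b), almost every $\varepsilon$ admits a $K$ and arbitrarily large $L$ with $\Theta(L)<KL/\xi$. For fixed $L$ this condition is open in $\varepsilon$. So Lemma 3.4 and (1.1) hold uniformly on a neighbourhood of $\varepsilon$. Let $\mathcal U$ be the union of these neighbourhoods and $(0,\varepsilon_0)$.

It remains to prove smoothness. The $n$-th derivative of $P^\varepsilon_{B_N}(0\in A)$ in $\log\varepsilon$ is the sum, over $y_1,\dots,y_n\in B_N$, of the joint cumulants of the pin indicators at $0,y_1,\dots,y_n$. Let $R=\max|y_i|>0$. These points split into nonempty sets $S\subset B_a$ and $T\subset B_b^c$ with $b-a\ge R/n-1$. For $S'\subset S$ and $T'\subset T$, Lemma 2.2 gives
$$0\le P(S'\cup T'\subset A)-P(S'\subset A)P(T'\subset A)\le\sum_{x\in S}u(x),$$
where $u$ belongs to the pair attached to $B_b$.

A joint cumulant is a polynomial in these moments, and it vanishes when they factorize. By Lemma 3.4 it is at most $C_ne^{-cR/n}$, locally uniformly on $\mathcal U$. All derivatives are thus bounded uniformly in $N$. Hence $\rho$ is smooth on $\mathcal U$, and so is $\mathcal F$ by (2.7). ∎

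### 3.5. From $\delta$-pinning to general potentials

*End of the proof of Theorem 1.3.* Let $\Lambda=B_N$. The symbol $o(1)$ refers to $N\to\infty$ followed by $\varepsilon\to0$. Under a reference law $\mathbf P$, let $A$ have law $P^\varepsilon_\Lambda$, and let $(z_y)_{y\in\Lambda}$ be i.i.d. with law $\mu$, independent of $A$. Let $h$ minimize $\mathcal E$ among functions equal to $z$ on $A\cap\Lambda$ and to $0$ outside $\Lambda$.

Expanding the product in Definition 1.1 gives $Z^{\varepsilon,\mu}_\Lambda/Z^\varepsilon_\Lambda=\mathbf Ee^{-\mathcal E(h)/2}$. It also shows that under $P^{\varepsilon,\mu}_\Lambda$ the field is $h$ plus a sample of $\mathbf N_A$, where $(A,z)$ has law $\mathbf P^\mu\propto e^{-\mathcal E(h)/2}\,\mathbf P$.

*The free energy.* Put $d_y=\operatorname{dist}(y,A\setminus\{y\})$. Disjoint bumps of radius $d_y/4$ show that
$$\mathcal E(h)\le C\sum_{y\in A\cap\Lambda}z_y^2\,d_y^{-2H}.$$
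For $y$ at distance at least $2\xi$ from $\Lambda^c$, (2.2), (2.3) and Lemma 2.3 give
$$\mathbf E[d_y^{-2H};y\in A]\le C\varepsilon\,\mathbf E\,d_y^{-3H}\le C\varepsilon\Big(\xi^{-3H}+\xi^{-d}\sum_{0<|w|\le\xi}|w|^{-3H}\Big)\le C\xi^{-d-1}.$$
Write $\operatorname{Ent}$ for relative entropy. By Jensen's inequality, for large $N$,
$$\operatorname{Ent}(\mathbf P^\mu|\mathbf P)+\tfrac12\mathbf E^\mu\mathcal E(h)=\log\frac{Z^\varepsilon_\Lambda}{Z^{\varepsilon,\mu}_\Lambda}\le C|\Lambda|\,\xi^{-d-1}.\tag{3.8}$$
Here $C$ also depends on the bound for the second moments. The left side is nonnegative, so (3.8) proves the claim on the free energy, uniformly in $\mu$. By convexity in $\log\varepsilon$, it also gives
$$\mathbf E^\mu|A\cap\Lambda|=(\rho_*+o(1))\,\xi^{-d}|\Lambda|.\tag{3.9}$$

*The field.* Fix $1\ll a\ll R$ and put $L=R\xi$. Tile $\mathbb Z^d$ by translates of $B_L$, one of which is centered at the random site $x$. For each such tiling, Lemma 2.2 lets us extend $\mathbf P$ by a set $A'\supset A$, independent of $z$, that consists of independent samples of $P_L^+$ in the tiles contained in $\Lambda$. All other sites belong to $A'$. We extend $\mathbf P^\mu$ with the same density as before.

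Relative entropy with respect to a product measure is superadditive. By (3.8), the law of $(A',z)$ in the tile of $x$ has, on average, relative entropy $O(R^d/\xi)$ with respect to $P_L^+\otimes\mu^{\otimes B_L}$. By Pinsker's inequality, their total variation distance is $o(1)$.

Let $B=B_{3a\xi}(x)$. Under the reference law, $|A'\cap B|$ has an exponential moment bounded uniformly in $\varepsilon$. This follows from Lemma 2.3 with the strength on $B$ raised to $e\varepsilon$. The entropy inequality and (3.5) therefore give
$$\mathbf E^\mu|A'\cap B|\le(\rho_*+C/R+o(1))\,\xi^{-d}|B| .$$
Compare this with (3.9). Since $A\subset A'$, the two sets agree on $B$ except with probability $Ca^d/R+o(1)$.

By Lemma 2.5, $A'$ is $\sqrt a\,\xi$-dense in $B$ except with probability $Ce^{-ca}+o(1)$. When both events occur, Lemma 2.7 and the chain rule show that $\mathbf N_A$ and $\mathbf N_{A'}$ have total variation distance at most $Ce^{-c\sqrt a}$ on $B_{a\xi}(x)$.

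Finally, $\mathbf E^\mu\mathcal E_B(h)=O(a^d/\xi)$ by (3.8). Choose a set $T\subset A'\cap B$ as in Lemma 2.1, depending only on $A'\cap B$. The values of $z$ on $T$ are tight, and $h=z$ there when the sets agree. On the two events above, Lemma 2.1 thus gives $\xi^{-H}\max_B|h|\to0$ in probability.

So the rescaled field around $x$ is close in law to the rescaled field under $P_L^+$. The latter is close to $Q$ by Theorem 1.2. Let $R\to\infty$ and then $a\to\infty$. ∎
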